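# The conjectures of Lehrer and Isaacs on unitriangular groups are false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N_{n,e}(q)$ be the number of irreducible characters of degree $q^e$ of the unitriangular group $U_n(q)$. Lehrer conjectured in 1974 that $N_{n,e}(q)$ is a polynomial in $q$, and Isaacs strengthened this conjecture in 2007. We prove that for every sufficiently large $n$ there is an $e$ for which $N_{n,e}(q)$ is not a polynomial. The proof uses no computer calculation.

## 1. Introduction

Every irreducible character degree of $U_n(q)$ is a power of $q$ [Is2]. Lehrer [Leh, Conjecture 6.3] conjectured that each $N_{n,e}(q)$ is a polynomial in $q$. Isaacs [Is3, Conjecture B] conjectured that it is a polynomial in $q-1$ with nonnegative integer coefficients. Both refine Higman's conjecture [Hi] that the class number of $U_n(q)$ is a polynomial.

The conjectures of Lehrer and Isaacs hold for $n\le13$ (Evseev [Ev]) and for $e\le 8$ (Marberg [Ma]). Polynomial formulas for the three largest degrees are due to Marjoram and Le [Le]. In the negative direction, Halasi and Pálfy [HP] found pattern subgroups whose class numbers are not polynomial. Pak and Soffer [PS] verified Higman's conjecture for $n\le16$ and found a non-polynomial term in an expansion of the class number of $U_{59}(q)$. That does not give a counterexample, because such terms might cancel. All three statements still appear as conjectures in October 2026 [CP].

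**Theorem 1.** *Let $Q$ be a set of prime powers containing infinitely many even and infinitely many odd numbers. For every sufficiently large $n$ there is an $e$ such that no polynomial agrees with $N_{n,e}$ on $Q$.*

So the conjectures of Lehrer and Isaacs are false, as is Marberg's refinement [Ma, Conjecture 1.2]. We do not compute an explicit $n$. The theorem does not decide Higman's conjecture, or Lehrer's conjecture restricted to odd $q$.

**Method.** Le, Magaard and Paolini [LMP, §4] determine characters in types $D_6$ and $E_6$ by cancelling "arms" against "legs" until a small core remains. They then read the dependence on the prime from a graph attached to the core. We use a similar arm–leg step in Lemma 2, and the prime $2$ is exceptional here as it is there. In our case this comes from a configuration of five flags in a projective plane, and the relevant graph is that of the Fano plane.

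The new step is to exclude cancellation. Section 3 uses arms and legs to replace characters by coadjoint orbits modulo $(q-1)^3$. Section 4 takes linear combinations over $n$ that isolate a restricted family of orbits. Sections 5–7 show that one asymptotic coefficient of this family detects the parity of $q$ only through the Fano plane, and always with the same sign.

**Conventions.** Throughout, $q\in Q$, $q>2$, $F=\mathbb F_q$, $v=q-1$, and $\psi$ is a nontrivial additive character of $F$. Let $\mathcal R$ be the ring of functions $Q\to\mathbb Q$ with bounded denominators, and put
$$\mathcal T_j=\mathbb Q[q]+v^j\mathcal R.$$
Elements of $\mathcal T_1$ are called *tame*. A function in $v\mathcal R$ with finitely many values vanishes for large $q$. This has two consequences:

- If $vg\in\mathcal T_{j+1}$, then $g\in\mathcal T_j$.
- The indicator function $\varepsilon$ of even $q$ is not tame.

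Fix a $\mathbb Q$-linear map $\partial:\mathcal R\to\mathbb Q$ with $\partial\mathcal T_1=0$ and $\partial\varepsilon=1$.

## 2. Crossing algebras and objects

For a nilpotent algebra $J$ and $f\in J^*$, put $B_f(x,y)=f(xy-yx)$. The coadjoint orbit of $f$ under $1+J$ has $q^{2e}$ elements, where $2e=\operatorname{rank}B_f$. We call $e$ its *exponent*. The exponent of a character of degree $q^e$ is also $e$.

Let $\Lambda$ be a set partition of an ordered set of $n$ *vertices*. Its parts are *strands*. An *arc* joins consecutive vertices of a strand; it opens at the first and closes at the second. Write $\alpha^+$ and $\alpha^-$ for the next and previous arcs in the strand, when they exist. The arc $(i,k)$ *crosses* $(j,l)$ if $i<j<k<l$. Let $\operatorname{arc}\Lambda$ and $\operatorname{cr}\Lambda$ count arcs and crossings, and let $d(\Lambda)=\sum(k-i-1)$, summed over arcs $(i,k)$.

The *crossing algebra* $J_\Lambda$ has basis $e_{\alpha\beta}$, where $\alpha$ crosses $\beta$ or $\beta=\alpha^+$. The product $e_{\alpha\beta}e_{\beta\gamma}$ is $e_{\alpha\gamma}$ if that is a basis element, and all other products vanish. The span $Z$ of the $e_{\alpha\alpha^+}$ annihilates $J_\Lambda$. A functional is *normalized* if it equals $1$ on each $e_{\alpha\alpha^+}$. A character is *normalized* if each $1+ce_{\alpha\alpha^+}$ acts by $\psi(c)$. Put
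$$W_\Lambda=t^{d(\Lambda)-\operatorname{cr}\Lambda}\sum t^{\text{exponent}},$$
summed over normalized irreducible characters of $1+J_\Lambda$. Define $W'_\Lambda$ in the same way using normalized coadjoint orbits. André's supercharacters [An] and Marberg's description of their constituents [Ma, §2] give
$$\sum_eN_{n,e}t^e=\sum_\Lambda v^{\operatorname{arc}\Lambda}W_\Lambda.\tag{1}$$

The same decomposition, with $W'_\Lambda$, holds for the coadjoint orbits of $U_n=1+\mathfrak u$. Here is the argument. Two-sided orbits in $\mathfrak u^*$ are indexed by partitions with nonzero labels on the arcs, and the diagonal torus permutes the labellings transitively. Let $\lambda=\sum e_{ij}^*$, summed over the arcs, and put
$$\mathfrak l=\{x:\lambda(x\mathfrak u)=0\},\qquad \mathfrak s=\{x:\lambda(x\mathfrak l)=0\}.$$
Modulo $\mathfrak l$, a basis of $\mathfrak s$ consists of the matrix units joining the opening vertices of crossing arcs. The two-sided orbit of $\lambda$ is the disjoint union of the conjugates of $\lambda+\mathfrak l^\perp$, whose stabilizer is $1+\mathfrak s$. The group $1+\mathfrak l$ is transitive on each coset of $\mathfrak s^\perp$ in that set. Restriction to $\mathfrak s$ therefore matches orbits with normalized orbits of $J_\Lambda$, and lowers exponents by $\dim\mathfrak u/\mathfrak s=d(\Lambda)-\operatorname{cr}\Lambda$.

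**Objects.** An *object* $X=(V,f)$ consists of an $F$-space $V$ with a finite ordered basis of vertices, and an endomorphism $f$ taken modulo filtered maps. A linear map is *filtered* if it sends each vertex into the span of the vertices that are not later. The vertices of all objects lie in one densely ordered set. Write $V_{<g}$ for the span of the vertices before $g$.

The trace pairing identifies $f$ with an element of $\mathfrak u^*$. So $X$ has an exponent $e(X)$ and a *shape* $\Lambda$. For $g\le g'$, the rank of $f:V_{<g}\to V/V_{<g'}$ counts the arcs opening before $g$ and closing at or after $g'$.

A *morphism* is a filtered map that commutes with the endomorphisms modulo filtered maps. The Krull–Schmidt theorem holds, and "summand" will mean indecomposable summand. If $X$ has $c$ summands, then the image of $\operatorname{Aut}X$ in the diagonal torus has order $v^c$. Its isomorphism class therefore consists of $v^{n-c}$ coadjoint orbits. Define the *defect* $k(X)$ as the number of strands minus $c$. Counting objects up to isomorphism, we get
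$$W'_\Lambda=\sum_{X\text{ of shape }\Lambda}v^{k(X)}t^{e(X)}.\tag{2}$$
An object with one strand $c_1<\dots<c_M$ is an *$M$-chain*. It is given by $fc_i=c_{i+1}$.

For objects on disjoint vertex sets, $e(X\oplus Y)=e(X)+e(Y)+\rho(X,Y)$, where
$$\rho(X,Y)=\dim\{\text{filtered maps }Y\to X\}-\dim\operatorname{Hom}(Y,X).\tag{3}$$
This is the rank of the part of $B_f$ pairing maps $X\to Y$ with maps $Y\to X$, so it is symmetric. Equivalently, it is the corresponding rank in $J_\Lambda$ plus the mixed terms of $d-\operatorname{cr}$. For sums of chains these numbers do not depend on $q$, since the nonzero entries of $B_f$ on $J_\Lambda$ form disjoint paths.

## 3. Arms and legs

The orbit method fails in characteristic $2$, but the following approximation suffices.

**Lemma 2.** *$W_\Lambda\equiv W'_\Lambda\pmod{v^3}$.*

*Proof.* The torus $T=(F^\times)^{\text{strands}}$ acts on $J=J_\Lambda$. It multiplies $e_{\alpha\beta}$ by the ratio of the coordinates of the two strands. For a partition $\pi$ of the strands into classes, let $T_\pi$ be the subgroup constant on classes. Decompose $J=\bigoplus J_{ab}$ by the classes of $\alpha$ and $\beta$, and put $J_0=\bigoplus J_{aa}$. Elements of a single $J_{ab}$ are *homogeneous*.

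A subgroup of $T$ has the same fixed points on $J$ and $J^*$ as the smallest $T_\pi$ containing it. By Glauberman's correspondence and lemma [Is1, 13.1 and 13.8], it also fixes the same characters and orbits. Thus every stabilizer is some $T_\pi$, of index $v^{\#\text{strands}-\#\text{classes}}$. By Möbius inversion, it suffices to compare $T_\pi$-fixed characters and orbits when this index is at most $v^2$. Then either every class has at most two strands, or one has three and all others have one. In particular $J_0^3\subseteq Z$ and $J_0^4=0$.

Order the crossings $e_{\alpha\beta}$ by the closing vertex of $\alpha$, and then by decreasing opening vertex of $\beta$. Initial segments give ideals $Z=I_0\subset I_1\subset\cdots$. For a $T_\pi$-fixed normalized $f$, follow Vergne [Ve] and put
$$K_j=\sum_{i\le j}\operatorname{rad}(B_f|_{I_i}),\qquad L_j=K_j^\perp .$$
Then $K_j$ is maximal isotropic in $I_j$, and $K_{j+1}=L_j\cap I_{j+1}$. If $K_{j+1}\ne K_j$, then $K_{j+1}=K_j+Fy$ with $y$ homogeneous, and
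$$L_{j+1}=\{x\in L_j:f([x,y])=0\}.$$
Inductively, $L_j$ is a subalgebra, $K_j$ is an ideal in it, and $L_jy+yL_j\subseteq K_j$. The spaces $L_j$ and $K_{j+1}$ depend only on $f|_{K_j}$. We need two facts.

**(a)** *If $J_{ab}J_{ba}\subseteq Z$, then $(K_j\cap J_{ab})(K_j\cap J_{ba})=0$.*

Take $x$ and $x'$ in these components, lying in the radicals of $I_i$ and $I_{i'}$. Suppose $xx'=\sum c_\alpha e_{\alpha\alpha^+}\neq0$, and take the first-closing $\alpha$ with $c_\alpha\ne0$. Then $x$ involves some $e_{\alpha\beta}$ and $x'$ involves $e_{\beta\alpha^+}$. Let $p$ be the diagonal idempotent supported on the arcs closing no later than $\alpha$. We have $px\in I_{i'}$ and $x'p\in I_i$. Hence
$$0=f([px,x'])+f([x'p,x])=f(pxx'-xx'p)=c_\alpha,$$
a contradiction.

**(b)** *If $K_{j+1}\cap J_0^2\not\subseteq K_j$, then $y$ can be chosen in $J_0^2$ so that it annihilates $K_{j+1}\cap J_0$.*

Start with $y\in J_0^2$, with last term $e_{\alpha\gamma}$. There is a $\beta$ in the same class such that $\alpha,\beta,\gamma$ cross pairwise. The only basis elements of $J_0$ that can have a nonzero product with $e_{\alpha\gamma}$ are $x=e_{\gamma^-\alpha}$ and $e_{\gamma\alpha^+}$. The latter lies outside $I_{j+1}$. No arc of the class closes between $\gamma^-$ and $\alpha$, so $x$, if it exists, comes after all other terms of $y$. An element of $\operatorname{rad}(B_f|_{I_i})\cap J_0$, with $i\le j$, that involved $x$ would therefore pair nontrivially with $y$. This contradicts isotropy. Hence $e_{\alpha\gamma}$ annihilates $K_j\cap J_0$, and it can serve as $y$.

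Now put
$$R_j=\{x\in K_j\cap J_0:f(x(K_j\cap J_0))=0\}.$$
Say that a linear character $\lambda$ of $1+K_j$ *matches* $f$ if it is invariant under $T_\pi$ and $1+L_j$, and
$$\lambda(1+x)=\psi(f(x))\quad\text{for }x\in R_j\cup(K_j\cap J_0^2).$$
We prove the following by downward induction on $j$: for matching $\lambda$ and $f$, the $T_\pi$-fixed irreducible characters of $1+L_j$ over $\lambda$, and its $T_\pi$-fixed orbits over $f|_{K_j}$, have the same exponents with multiplicity. For the last $j$ we have $K_j=L_j$, so this is trivial. The case $j=0$ proves the lemma.

Suppose $K_{j+1}=K_j+Fy$. We first show that
$$\lambda([1+x,1+cy])=\psi(cf([x,y]))\qquad(x\in L_j,\ c\in F).\tag{4}$$
Both sides are multiplicative in $1+x$, so take $x$ homogeneous, and absorb $c$ into $y$. The commutator is $1+[x,y](1+x)^{-1}(1+y)^{-1}$. Torus invariance makes $\lambda$ trivial on $1+(K_j\cap J_{ab})$ for $a\ne b$. This settles all but two cases.

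- Let $x,y\in J_{aa}$. The commutator is $1+[x,y](1-x-y)$, which lies in $1+(K_j\cap J_0^2)$. Also $f([x,y]x)=f([x,y]y)=0$, since $f([K_j,L_j])=0$. This gives (4).
- Let $x\in J_{ab}$ and $y\in J_{ba}$ with $a\ne b$. Block elimination shows that the left side is $\lambda(1-yx)/\lambda(1-xy)$. It suffices to show that $xy,yx\in R_j$. If $a$ has at most two strands, then $xy\in R_j$ by (a). Otherwise $b$ has one strand, and (a) gives $f(xyk)=f(y\cdot kx)=0$ for $k\in K_j\cap J_{aa}$. The argument for $yx$ is the same.

Both $\lambda$ and $f|_{K_j}$ have $q$ extensions to the next level. If $y\notin J_0$, each has one $T_\pi$-fixed extension, and these match. If $y\in J_0$, all extensions are fixed, and we pair them as follows.

- If $R_{j+1}\not\subseteq K_j$, pair extensions that agree on $R_{j+1}$. This is possible because $1+x\mapsto\psi(f(x))$ is a character of $1+R_{j+1}$. By (b), paired extensions match.
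- If $R_{j+1}\subseteq K_j$, then (b) gives $K_{j+1}\cap J_0^2\subseteq K_j$. Any pairing then gives matching extensions.

If $L_{j+1}=L_j$, sum the induction hypothesis over the pairs. Otherwise, cancel the arm $L_j/L_{j+1}$ against the leg $Fy$. By (4), the $q$ extensions of $\lambda$ are conjugate, with stabilizer $1+L_{j+1}$. Clifford induction from one fixed extension is a bijection that raises exponents by one. The extensions of $f$ are likewise conjugate with that stabilizer, and $1+Fy$ is transitive on the relevant fibres of $L_j^*\to L_{j+1}^*$. This gives a bijection of orbits that also raises exponents by one. ∎

## 4. Reduction to plateaux

**Lemma 3.** *Fix a partition $\Lambda$ and two strands $A,B$. The number of indecomposable objects $X$ of shape $\{A,B\}$ with prescribed values $\rho(X,C)$, for all other strands $C$, is a polynomial in $q$. The exponent $e(X)$ depends only on $A$ and $B$.*

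*Proof.* List $A\cup B$ in order as a word in two letters. Each crossing corresponds to adjacent distinct letters, in positions $j,j+1$ say. A normalized functional assigns a scalar $x_j$ to each crossing. No product of two crossings is a crossing, so all orbits have the same size. One orbit is decomposable, and every other isomorphism class consists of $v$ orbits. It therefore suffices to count the tuples $(x_j)$, since a rational function with integer values on $Q$ is a polynomial.

Let $C=(c_1,c_2,\dots)$. A kernel vector of the pairing that defines $\rho(X,C)$ is a sequence $y_i\in F^2$. Its coordinates correspond to the arcs of $A$ and $B$ over $c_i$. A coordinate must vanish unless its arc exists and closes before $c_{i+1}$. The equations are
$$y_{i+1}(\gamma)=\sum_\alpha y_i(\alpha)f(e_{\alpha\gamma})$$
for the arcs $\gamma$ over $c_{i+1}$ that open after $c_i$. A scalar $x_j$ occurs here only if the word between $c_i$ and $c_{i+1}$ has exactly one change of letter.

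Follow the subspace of $F^2$ formed by the current values of partial solutions. It undergoes a fixed sequence of operations: intersection with, projection to, or addition of a coordinate subspace, and application of an elementary matrix $E_j$ with entry $x_j$. Matrices applied in direct succession have indices $j,j+2,\dots$. Every other nontrivial operation leaves a coordinate subspace. Thus the kernel dimension is determined by which products $E_jE_{j+2}\cdots E_h$ carry a given coordinate axis to a given coordinate axis.

For each parity of $j$, pull back the two axes by the successive partial products. Each $x_j$ replaces one of two points of $\mathbb P^1(F)$ by an arbitrary point different from the other. All the ranks are determined by the coincidences among these points. The number of sequences with prescribed coincidences is zero or a product of falling factorials. ∎

A *plateau* of height $r$ is a partition with $r$ strands and no singletons, whose first $r$ vertices begin the strands and whose last $r$ vertices end them.

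**Proposition 4.** *Suppose that, for infinitely many $n$, all $N_{n,e}$ are polynomial on $Q$. Then, for all $r,m,e$, the number of objects of defect $2$ and exponent $e$ whose shape is a plateau of height $r$ on $2r+m$ vertices is tame.*

*Proof.* By (2) and Lemmas 2 and 3, every $W_\Lambda$ has coefficients in $\mathcal T_2$.

For a partition without singletons, let $h_0,h_1,\dots$ count the arcs over its successive gaps, including the two outer gaps. Inserting a singleton in gap $i$ multiplies $W_\Lambda$ by $t^{h_i}$. Define a $\mathbb Q(t)$-linear map by $\mathcal L(y^n)=\sum_eN_{n,e}t^e$. By (1),
$$\mathcal L(g)=\sum_{\Lambda\text{ without singletons}}v^{\operatorname{arc}\Lambda}\,W_\Lambda\sum\operatorname{Res}\frac{g(y)}{\prod_i(y-t^{h_i})}.$$

The monomials $y^n$, for $n$ in any infinite set, span $\mathbb Q(t)[y]$ modulo any product of powers of the $y-t^h$. Otherwise a nontrivial sum $\sum_hp_h(n)t^{hn}$, with polynomials $p_h$ over $\mathbb Q(t)$, would vanish for infinitely many $n$. Comparing degrees in $t$ rules this out.

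We may therefore choose $g$ so that $\mathcal L(g)$ is polynomial in $q$, $g$ agrees to high order with $(y-t^r)^m$ at $t^r$, and $g$ vanishes to high order at every other $t^h$ with $h\le r+m+2$.

Modulo $v^{r+m+3}$, only partitions with at least $m+1$ gaps of height $r$ then contribute. They have at least $r+m$ arcs. Those with more arcs contribute elements of $\mathcal T_{r+m+3}\otimes\mathbb Q(t)$. Hence
$$\sum_\Lambda W_\Lambda\prod_{h_i\ne r}(t^r-t^{h_i})^{-1}\in\mathcal T_3\otimes\mathbb Q(t),\tag{5}$$
where the sum is over those with exactly $r+m$ arcs.

Such a partition begins $r$ strands, makes $m$ moves that each return to height $r$, and ends $r$ strands. Each move is one of the following:

1. An arc $\alpha$ closes and an arc $\gamma$ opens at the same vertex.
2. An arc $\alpha$ closes, and $\gamma$ opens at the next vertex.
3. An arc $\gamma$ opens, and a different arc $\alpha$ closes at the next vertex.
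4. A new strand of two adjacent vertices is inserted.

Keep the rest of the partition fixed, and write $W_1,W_2,W_3$ for the values of $W$ under the first three moves. In case 3, $e_{\alpha\gamma}$ annihilates the crossing algebra. A trivial central character on its span gives case 2. Each of the $v$ nontrivial ones gives case 1, after rescaling. Accounting for $d-\operatorname{cr}$ yields $W_3=tW_2+vt^rW_1$. Therefore
$$W_1+\frac{W_2}{t^r-t^{r-1}}+\frac{W_3}{t^r-t^{r+1}}=\Bigl(1+\frac v{1-t}\Bigr)W_1.$$
Move 4 just contributes the factor $t^{2r}/(t^r-t^{r+1})$.

Let $P_j$ be the sum of $W_\Lambda$ over plateaux of height $r$ on $2r+j$ vertices. Up to a nonzero factor in $\mathbb Q(t)$, the sum (5) is
$$\sum_j\binom mj\Bigl(1+\frac v{1-t}\Bigr)^j\Bigl(\frac{t^r}{1-t}\Bigr)^{m-j}P_j.$$
By induction on $m$, the coefficients of $P_m$ lie in $\mathcal T_3$. Apply Lemma 2 and (2), subtract the polynomial contributions of defects $0$ and $1$, and divide by $v^2$. ∎

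## 5. Excess and splitting

From now on all shapes are plateaux, and we only compare objects whose direct sum is also a plateau. Write $r_X$ for the height and $n_X$ for the number of vertices. Define the *excesses*
$$\xi(X)=e(X)-\tfrac12(r_X-1)(n_X-r_X),$$
$$\xi(X,Y)=\rho(X,Y)-\tfrac12(r_Xn_Y+r_Yn_X)+r_Xr_Y.$$
Then $\xi(X\oplus Y)=\xi(X)+\xi(Y)+\xi(X,Y)$.

The *inner word* of two strands lists their vertices in order, with the first and last omitted. A letter is *isolated* if it has no neighbour different from itself.

**Lemma 5.** *All excesses are nonnegative. Let $C$ be an $M$-chain, and suppose $X$ has $b$ vertices before $c_1$ and $a$ vertices after $c_M$. Then*
$$\rho(X,C)\ge n_X-a-b,\qquad \rho(X,C)\ge r_X(M-2)+a+b.\tag{6}$$
*If $\xi(X,C)=0$, both are equalities, and no inner word of $C$ with a strand of $X$ has an isolated letter.*

*Proof.* Two strands $A,B$ contribute the length of their inner word to $d$. Their crossings correspond to its adjacent distinct letters. So their contribution to $d-\operatorname{cr}$ is the number of maximal alternating segments.

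An occurrence of $ABA$ corresponds to two crossings $e_{\beta\alpha},e_{\alpha\beta^+}$ with $\beta$ in $B$. These pair to $1$ under $B_f$. Any other crossing that pairs nontrivially with $e_{\alpha\beta^+}$ has a first arc closing after $\beta$. The functionals $B_f(\,\cdot\,,e_{\alpha\beta^+})$ from all alternating triples are therefore independent. Checking one segment at a time gives
$$\#\text{segments}+\#ABA=\#\text{letters }A+\#\text{isolated letters }B.$$
So $\rho(X,Y)$ is at least the sum of the right side over strands $A$ of $X$ and $B$ of $Y$. The same holds with $X$ and $Y$ exchanged. This gives (6), and averaging gives the assertions about $\xi(X,Y)$. Using all triples within $X$ gives $\xi(X)\ge0$. ∎

Objects and morphisms also make sense when vertices may be tied in the order. To *collapse* an interval is to declare its points tied. By (3), collapsing intervals that contain no vertex of $Y$ does not affect $\rho(X,Y)$.

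**Lemma 6.**

1. *If $\xi(X,C)=0$, every vector of $V_{<c_1}$ is the image of $c_1$ under a morphism $C\to X$.*
2. *Let $C^\pm$ be $M$-chains with $c_i^-<c_i^+<c_{i+1}^-$ and $\xi(X,C^\pm)=0$. Suppose $X$ has $w$ vertices between $c_1^-$ and $c_1^+$. After collapsing all the intervals $[c_i^-,c_i^+]$, we have $X\cong C^w\oplus X'$, where $C$ is the chain on the collapsed points.*
3. *If $X\cong X_1\oplus X_2$ after collapsing, and each collapsed interval supports only one of $X_1,X_2$, then the splitting holds before collapsing.*

*Proof.* A morphism $C\to X$ is a sequence $y_i\in V_{<c_i}$ with $fy_i-y_{i+1}\in V_{<c_i}$, where $y_{M+1}=0$. Move $c_1$ to the left past $w$ vertices of $X$. By (6), $\rho$ rises by at least $w$. By (3), the dimension of the morphism space falls by at least $2w$. The new conditions are that $y_1$ and $fy_1-y_2$ have zero coordinates at those $w$ vertices. These $2w$ conditions are therefore independent. This proves part 1.

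Dually, move $c_1^-$ to the right and use the second inequality of (6). This shows that morphisms $X\to C^-$ realize every functional on the $w$ vertices passed. After collapsing, we obtain morphisms $C^w\to X\to C^w$ whose composite is the identity on the first diagonal block. All diagonal blocks of an endomorphism of $C^w$ are equal, so the composite is invertible. This proves part 2.

For part 3, the projection $p$ onto $X_1$ is $0$ or $1$ on each collapsed diagonal block. Since $p[p,f]p=(1-p)[p,f](1-p)=0$, the commutator $[p,f]$ vanishes on those blocks. Both $p$ and $[p,f]$ are therefore filtered for the original order. ∎

## 6. Block objects and the Fano plane

### 6.1. Configurations

Consider distinct labelled points and distinct labelled lines in $\mathbb P^2(F)$. A *relation* is an incidence, a collinear triple, or a concurrent triple.

In the Fano plane, omit two lines and the two points on neither of them. The remaining five points and five lines have nine incidences, two collinear triples and two concurrent triples. Any labelling of this set of relations is a *Fano set*. The nine incidences form an $8$-cycle and a disjoint edge. So some Fano set contains $p_i\in l_i$ for $i=1,\dots,5$.

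**Lemma 7.** *Take at most five points and five lines, or at most six points and two lines. The number of configurations satisfying at least a given set $\sigma$ of relations is a polynomial in $q$, unless $\sigma$ is a Fano set. In that case it is a polynomial plus $\varepsilon\,|\mathrm{PGL}_3(q)|$.*

*Proof.* We use a graph reduction in the spirit of Glynn [Gl]. Form a bipartite graph whose *main* vertices are the given points and lines. Add an *auxiliary* line for each collinear triple and an auxiliary point for each concurrent triple. Auxiliary vertices are adjacent only to main vertices.

Count incidence-preserving maps of such graphs to the plane using these rules:

- A vertex of degree $0$ or $1$ contributes a factor $q^2+q+1$ or $q+1$.
- For a vertex of degree $2$, take the count without it, and add $q$ times that count with its two neighbours identified.
- In a $4$-cycle, the two points or the two lines must have the same image. Apply inclusion–exclusion.

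A merged vertex is main if one of its constituents was main. The rules end at graphs with minimum degree at least $3$ and no $4$-cycle. A nonempty such graph has at least seven points and seven lines. Five main lines allow at most two auxiliary points, four allow at most one, and two allow none. The dual bounds also hold. So the only nonempty outcome is the Fano graph, with ten main vertices.

Requiring the main vertices to have distinct images adds, by inclusion–exclusion, only graphs with fewer main vertices. If a reduction reaches the Fano graph with all ten, then $\sigma$ is contained in a Fano set. Its graph then has no $4$-cycle, and any reduction would have lost a main vertex. Thus $\sigma$ is itself a Fano set.

Proper quotients of the Fano graph reduce to the empty graph, so its non-injective maps have a polynomial count. An injective map is determined by a projective frame whose three diagonal points are collinear. There are $\varepsilon|\mathrm{PGL}_3(q)|$ of these. ∎

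### 6.2. Block objects

Take seven successive intervals $\Delta_1,\dots,\Delta_7$ and collapse them. Let $C$ be the chain on $\Delta_1,\Delta_3,\Delta_4,\Delta_5,\Delta_7$, and $D$ the chain on $\Delta_2,\Delta_4,\Delta_6$. A *block object of type $(\ell,d)$* is an object that collapses to $C^\ell\oplus D^d$. Its summands are again block objects.

Group the vertices as $\Delta_1$, $\Delta_2\cup\Delta_3$, $\Delta_4$, $\Delta_5\cup\Delta_6$, $\Delta_7$, spanning spaces $V_1,\dots,V_5$. After a filtered change of basis, $f=f_1+f_0$, where $f_1V_i\subseteq V_{i+1}$ and $f_0V_i\subseteq V_i$. As a quiver representation, $f_1$ is a sum of $\ell$ intervals $[1,5]$ and $d$ intervals $[2,4]$. There are no nonzero maps between these two interval representations.

Transporting the coordinate flags along $f_1$ gives a *flag datum*. It consists of spaces $L,S$ of dimensions $\ell,d$, with four complete flags in $L$, two in $S$, and one in $L\oplus S$. Let $H\subseteq\operatorname{End}L\oplus\operatorname{End}S$ consist of the maps that strictly lower all these flags.

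Equivalently, $H$ is the centralizer of $f_1$ in the block-diagonal part of $\mathfrak u$. Conjugation by the block-unitriangular group translates $f_0$ by exactly the functionals that vanish on $H$. Block objects are therefore classified by a flag datum together with $\varphi=f_0|_H\in H^*$, up to isomorphism. The rank of $B_f$ is twice the codimension of $H$ in that block-diagonal part, plus $\operatorname{rank}B_\varphi$. This gives
$$\xi=\binom\ell2+\binom d2-\dim H+\tfrac12\operatorname{rank}B_\varphi.\tag{7}$$

**Lemma 8.** *Fix the vertex sets of the summands, with total defect $2$, and prescribe all excesses $\xi(X)$ and $\xi(X,Y)$ of summands. The number of such block objects is tame, provided we exclude those having a summand of type $(3,0)$ with $\varphi=0$.*

*Proof.* There are two summands of height $2$, or one of height $3$. All other summands are chains. The parts of $H$ between a chain and another summand are intersections of subspaces in the flag datum, or annihilators of their sums.

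*Two summands of height $2$.* Each is one of the following:

- a configuration on $\mathbb P^1$ with at least three distinct points;
- the unique indecomposable datum of type $(1,1)$;
- two chains joined by a nonzero $\varphi$ on a one-dimensional $H$.

In the first two cases $H=0$. The spaces of maps between the summands are cut out by conditions $y(A)\subseteq A'$ on flag subspaces. Their dimensions are determined by coincidences among the points, unless all nontrivial conditions have the form $y(p_i)\subseteq p_i'$. That can happen in only one of the two directions. The only further information then needed is whether a projectivity carries these $p_i$ to the $p_i'$. Three distinct pairs determine a projectivity, so the resulting counts are polynomial.

If one summand has $\varphi\ne0$, the additional rank in (7) is again determined by coincidences. If both do, the nonzero entries of the additional matrix form a forest, so its rank does not depend on $q$.

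*One summand of height $3$ with decomposable flag datum.* Suppose the indecomposable pieces have dimensions $2$ and $1$. Then $H$ consists of maps between them in one direction and has dimension at most $2$. Up to scaling, $\varphi$ specifies at most one more point of $\mathbb P^1$, and coincidences determine all ranks. If there are three pieces, $H$ is spanned by matrix units in $\mathfrak u_3$. Then $\varphi$ can be normalized to have two entries equal to $1$ and the others zero, and its support determines all ranks. These counts are polynomial.

*One summand of height $3$ with indecomposable flag datum.* The datum has automorphism group $F^\times(1+H)$. Scaling $\varphi$ preserves all ranks and acts freely on the classes with $\varphi\ne0$. Their number is thus divisible by $v$.

The classes with $\varphi=0$ are counted by
$$\sum q^{\dim H}/|\mathrm{PGL}_3(q)|,\tag{8}$$
summed over indecomposable configurations in $\mathbb P^2(F)$. Including the decomposable ones adds a rational function of $q$, since their pieces have dimension at most $2$. Type $(0,3)$ consists of three flags. Types $(2,1)$ and $(1,2)$ involve at most six points and two lines.

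The coincidences and relations determine all intersections and sums. They also determine $\dim H$. Indeed, a nilpotent map of rank two lowers only one flag. A nilpotent map of rank one lowers $(p,l)$ exactly when its image is $p$ or its kernel is $l$. By Lemma 7 and inclusion–exclusion, the count is a rational function of $q$. Being integer-valued, it is a polynomial. ∎

**Lemma 9.** *Let $\Phi_\nu=\sum t^{\xi(X)}$, summed over block objects of type $(\nu,0)$ and defect $2$. There is a $j_0$ such that every $\partial\Phi_\nu$ is divisible by $t^{j_0}$, and its coefficient of $t^{j_0}$ is unbounded as $\nu\to\infty$.*

*Proof.* By Lemma 8, only a summand of type $(3,0)$ with $\varphi=0$ matters. Fix its vertices and those of the other $\nu-3$ chains, and call this an *arrangement*. The summand is given by five flags
$$F_i^\bullet:\ 0\subset p_i\subset l_i\subset F^3 .$$
Suppose a chain follows $a_i$ vertices of the summand in the $i$th interval. By (7), it contributes a constant minus
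$$\dim\bigcap_iF_i^{a_i}+\operatorname{codim}\sum_iF_i^{a_i}\tag{9}$$
to the excess.

Use (8), including decomposable configurations as before. By Lemma 7, configurations with a repeated point or line contribute a rational function. If the points and lines are distinct, then $H=0$. Each term of (9) is then either a constant, or a constant plus the indicator that a certain set of relations holds. The weight therefore has the form
$$t^c\prod_j\bigl(1+(t^{-1}-1)\,[\sigma_j\text{ holds}]\bigr).$$
Expand the product and apply Lemma 7. The rational part of the total count is integer-valued, hence polynomial. So the arrangement contributes
$$t^c\sum_\Omega(t^{-1}-1)^{|\Omega|}$$
to $\partial\Phi_\nu$. The sum is over the sets $\Omega$ for which $\bigcup_{j\in\Omega}\sigma_j$, together with the five flag incidences, is a Fano set. This expression is zero or has positive lowest coefficient.

It is nonzero for some arrangement. Take a Fano set containing the flag incidences, and use one chain for each of its other eight relations:

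- for $p_i\in l_j$, take $a_i=1$, $a_j=2$, and the other entries $3$;
- for a concurrent triple, take its entries $2$ and the others $3$;
- for a collinear triple, take its entries $1$ and the others $0$.

Let $j_0$ be the least order in $t$ of a nonzero contribution, attained with $\nu=\nu_0$. Adding a chain that is first in every interval, or last in every interval, does not change the excess. So for $\nu\ge\nu_0$ the coefficient of $t^{j_0}$ is at least $\nu-\nu_0+1$. ∎

## 7. Proof of Theorem 1

Put $s_X=(n_X-3r_X)/2$, and give $X$ the weight
$$\eta^{k(X)}\,t^{\xi(X)}\,z^{r_X-s_X}\,w^{s_X}.$$
We work modulo $(\eta^3,t^{j_0+1})$. A summand is *perfect* if it is a chain and has excess zero with every other summand. By Lemma 5, in an object of nonzero weight the imperfect summands have total height bounded in terms of $j_0$.

For each generating series $A$ below, the $\eta^0$ coefficient $A_0$ does not depend on $q$. The $\eta^1$ coefficient is polynomial in $q$, by Lemma 3 and the description of block objects of height $2$. Let $\partial A$ denote $\partial$ applied to the $\eta^2$ coefficient. Then
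$$\partial(AB)=A_0\,\partial B+B_0\,\partial A.$$

### Step 1. Cutting at perfect 3-chains

Consider an object with a perfect $3$-chain. Since their inner words have no isolated letters, its perfect $3$-chains $D_0,\dots,D_p$ occur in the same order at their first, second and third vertices. Write $d_{i,h}$ for the vertices of $D_i$. The three intervals $(d_{i-1,h},d_{i,h})$ form the $i$th *cell*.

Let $X$ be another summand. For each $D_i$, equality in (6) gives
$$a+b=r_X+s_X.\tag{10}$$
Thus $s_X$ is an integer and $s_X\le r_X$. Suppose $X$ has $w_1,w_2,w_3$ vertices in the intervals of a cell. Then $w_1=w_3$ by (10), and $w_2\ge w_1$ by Lemma 6(2). Call $w_2-w_1$ the *charge* of $X$ in that cell. If the charge is zero, Lemma 6 shows that $X$ either misses the cell or lies inside it as a block object of type $(0,w_1)$.

Let $E$ and $E'$ be the spans of the vertices of $X$ in $(d_{0,1},d_{0,2})$ and $(d_{p,2},d_{p,3})$. Each strand of $X$ meets both intervals, since there are no isolated letters. Counting vertices and using (10) gives
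$$\text{total charge of }X=s_X-(\dim E-r_X)-(\dim E'-r_X)\le s_X.\tag{11}$$
So if $s$ is the sum of the $s_X$, at most $s$ cells carry charge.

A cell with no charge contains a block object of type $(0,d)$ with no perfect chain. This object collapses to copies of an adjacent perfect chain, so it has excess zero with everything outside the cell. We may delete it together with the following perfect $3$-chain. Conversely, we may insert any such pair immediately after any perfect $3$-chain. Neither operation changes which other summands are perfect.

Deleting all uncharged cells leaves a *skeleton*. The coefficient of $w^s$ in the generating series of objects with a perfect $3$-chain is therefore
$$F_s(z)=\sum_{p\le s}\frac{K_{s,p}(z)}{(1-I(z))^{p+1}}.\tag{12}$$
Here $K_{s,p}$ counts skeletons with $p$ cells, and $I$ counts an uncharged cell together with its following chain. Both are polynomials. We have $I_0\equiv z\pmod t$, and $\partial I=0$ by Lemma 8.

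### Step 2. Cutting at perfect 5-chains

Consider a skeleton with $p=s$. Every cell has charge one, and equality holds in (11) for every summand. So each strand of a summand other than the $D_i$ has exactly one vertex in $E$ and one in $E'$.

For a perfect $5$-chain $C$, the vertex $c_3$ lies in a cell, which we call *marked*. The vertices $c_2$ and $c_4$ lie in $(d_{0,1},d_{0,2})$ and $(d_{s,2},d_{s,3})$. By (7), the perfect $5$-chains occur in the same order at all five vertices.

Let $X\ne C$ be a summand with $s_X>0$. It misses the cell marked by $C$. Suppose it has $b$ vertices before $c_1$ and $a$ vertices after $c_5$. By (6), $a+b=s_X$. Since no letter is isolated, a strand of $X$ has a non-initial vertex before $c_2$ exactly when it begins before $c_1$. So there are exactly $b$ such vertices. Similarly, there are exactly $a$ non-final vertices after $c_4$.

**Claim.** *The charge of $X$ in the cells before $c_3$ is $b$.*

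Call this charge $\kappa$, and put $O=V_{<d_{0,1}}$. Every arc from $O$ ends in $E$, and $\dim E=r_X$. The rank description of the shape shows that $f$ induces injections
$$O\to(O+E)/O\to V/(O+E).$$
By Lemma 6(1), $f^2V_{<c_1}\subseteq V_{<c_3}$.

Collapse the three intervals between $D_0$ and the last $D_i$ whose middle vertex precedes $c_3$. Split off the $3$-chains given by Lemma 6(2). The complement contains $O$, and it has exactly $\kappa$ vertices between $d_{0,2}$ and $c_3$. The map $f^2:O\to V/(O+E)$ respects this splitting. Its injectivity gives $b\le\kappa$.

By reversing the order and transposing, the charge after $c_3$ is at least $a$. The total is $s_X=a+b$, which proves the claim.

Now take consecutive perfect $5$-chains $C^-,C^+$, marking cells $i<j$, and a summand $X\ne C^\pm$ with $s_X>0$. It has the same number $\ell$ of vertices in each interval $(c_h^-,c_h^+)$ with $h\ne3$. By the claim, it has $d$, $\ell+d$, $d$ vertices in the three intervals between $D_i$ and $D_{j-1}$, for some $d$.

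Collapse these seven intervals. By Lemma 6(2) and Krull–Schmidt, $C^\ell\oplus D^d$ splits off from $X$, and it accounts for all vertices of $X$ in them. By Lemma 6(3), $X$ either misses these intervals or lies inside them as a block object.

A summand with $s_X=0$ has $a=b=0$ with respect to $C^\pm$, so it misses the four intervals $(c_h^-,c_h^+)$ with $h\ne3$. Unless it is some $D_i$, Step 1 shows that it lies in one cell or misses all cells.

It follows that the vertices in
$$(c_h^-,c_h^+]\quad(h=1,2,4,5),\qquad (d_{i,h},d_{j,h}]\quad(h=1,2,3)$$
form a block object that splits off. Call it a *segment*. It collapses to copies of $C^+$ and $D_j$, so it has excess zero with everything outside. As in Step 1, a segment can be deleted, and any segment can be inserted after any marked cell. Hence
$$\sum_sK_{s,s}(z)w^s=P+\frac A{1-G}.\tag{13}$$
Here $P$ counts the skeletons with no marked cell, $A$ those with one, and $G$ the segments. These are polynomials in $z,w$, because $s_X\le r_X$ and the imperfect summands have bounded total height. Modulo $t$, we have $A_0\equiv z^2w$ and $G_0\equiv zw$.

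### Step 3. Segments detect the parity of $q$

Let $B(w)$ count block objects of types $(\nu,0)$ with no perfect chain, including the empty object. It is a polynomial with $B_0\equiv1\pmod t$.

In any block object of type $(\nu,0)$, each other summand lies entirely before or entirely after a given perfect chain $C$, in all five intervals. To see this, add a chain first in every interval and a chain last in every interval. Apply Lemma 6(2) to each of them paired with $C$. The two resulting lower bounds on vertex counts add up to the whole summand, so they are equalities, and Lemma 6(3) applies.

The series of all these objects is therefore $B/(1-wB)$, and
$$\sum_\nu\partial\Phi_\nu\,w^\nu=\frac{\partial B}{(1-wB_0)^2}.$$
By Lemma 9, $\partial B=t^{j_0}\beta(w)$ for a polynomial $\beta\in\mathbb Q[w]$ such that $\beta/(1-w)^2$ has unbounded coefficients. Thus $\beta(1)\neq0$.

By Lemma 8, only segments with a summand of type $(3,0)$ contribute to $\partial G$. Their other summands are chains. This summand and the $5$-chains form an object counted by $B$, followed by one perfect $5$-chain. Each cell contains one of their middle vertices, together with an arbitrary family of $3$-chains with no perfect member. By (7), these $3$-chains have excess zero with every summand of type $(\ell,0)$.

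Each cell, with its following perfect $3$-chain, therefore contributes the same factor $u=u(z,t)$, where $u\equiv z\pmod t$. We obtain
$$\partial G=uw\,(\partial B)(uw)=t^{j_0}zw\,\beta(zw).\tag{14}$$

### Step 4. The contradiction

Suppose Theorem 1 is false. Then Proposition 4 applies.

Fix $s$, and consider plateaux of large odd height $r$ on $3r+2s$ vertices. Every such object of nonzero weight has a perfect $3$-chain. Indeed, all but boundedly many of its strands are perfect chains. If one has length $M$, then equality in (6) gives $3r+2s\equiv rM\pmod 2$, so $M$ is odd. For large $r$, the number of vertices prevents all perfect chains from having length at least $5$.

By Proposition 4, the coefficient of $z^N$ in $\partial F_s$ therefore vanishes for all large $N$ with $N+s$ odd.

Let $z_0\in\mathbb Q[t]/(t^{j_0+1})$ be the root of $I_0(z)=1$ with $z_0\equiv1\pmod t$. Since $t$ is nilpotent, $1-I_0$ is $z_0-z$ times a unit of the polynomial ring. By (12) and $\partial I=0$, the coefficient of $z^N$ in $\partial F_s$ is, for large $N$, equal to $z_0^{-N}$ times a polynomial in $N$. The coefficient of $N^s$ in this polynomial is a unit times $(\partial K_{s,s})(z_0)$. Hence
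$$(\partial K_{s,s})(z_0)=0\qquad\text{for every }s.$$

Apply $\partial$ to (13), put $z=z_0$, and clear denominators. This gives the polynomial identity
$$(1-G_0)^2\,\partial P+(1-G_0)\,\partial A+A_0\,\partial G=0.$$
Substitute the root $w_0\equiv1\pmod t$ of $G_0(z_0,w)=1$. By (14), the result is $t^{j_0}\beta(1)=0$ in $\mathbb Q[t]/(t^{j_0+1})$. This contradicts $\beta(1)\ne0$ and proves Theorem 1. ∎

## References

[An] C. A. M. André, *Basic characters of the unitriangular group*, J. Algebra 175 (1995), 287–319.

[CP] *Characters and polynomiality for maximal parabolic unipotent radicals in finite classical groups*, arXiv:2610.29976.

[Ev] A. Evseev, *Reduction for characters of finite algebra groups*, J. Algebra 325 (2011), 321–351.

[Gl] D. G. Glynn, *Rings of geometries II*, J. Combin. Theory Ser. A 49 (1988), 26–66.

[Hi] G. Higman, *Enumerating $p$-groups. I: Inequalities*, Proc. London Math. Soc. (3) 10 (1960), 24–30.

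[HP] Z. Halasi and P. P. Pálfy, *The number of conjugacy classes in pattern groups is not a polynomial function*, J. Group Theory 14 (2011), 841–854.

[Is1] I. M. Isaacs, *Character Theory of Finite Groups*, Academic Press, 1976.

[Is2] I. M. Isaacs, *Characters of groups associated with finite algebras*, J. Algebra 177 (1995), 708–730.

[Is3] I. M. Isaacs, *Counting characters of upper triangular groups*, J. Algebra 315 (2007), 698–719.

[Le] T. Le, *Counting irreducible representations of large degree of the upper triangular groups*, J. Algebra 324 (2010), 1803–1817.

[Leh] G. I. Lehrer, *Discrete series and the unipotent subgroup*, Compositio Math. 28 (1974), 9–19.

[LMP] T. Le, K. Magaard and A. Paolini, *The irreducible characters of the Sylow $p$-subgroups of the Chevalley groups $\mathrm D_6(p^f)$ and $\mathrm E_6(p^f)$*, arXiv preprint, December 2017.

[Ma] E. Marberg, *Combinatorial methods of character enumeration for the unitriangular group*, J. Algebra 345 (2011), 295–323; arXiv:1012.2341.

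[PS] I. Pak and A. Soffer, *On Higman's $k(U_n(\mathbb F_q))$ conjecture*, arXiv:1507.00411.

[Ve] M. Vergne, *Construction de sous-algèbres subordonnées à un élément du dual d'une algèbre de Lie résoluble*, C. R. Acad. Sci. Paris Sér. A 270 (1970), 173–175.
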